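\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Reach}{\mathrm{Reach}}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\own}{\mathrm{own}}

\title{No generic quantum speedup for dynamic programming on path decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dynamic programming and Grover search are two general ways to improve on exhaustive search, and sometimes they can be combined. Ambainis et al.\ and Glos et al.\ obtained quantum speedups for dynamic programming over the hypercube and over lattices, using only oracle access to the transitions. These speedups are far from quadratic, whereas the known lower bounds are the square-root bounds inherited from unstructured search.

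We show that, in general, no polynomial speedup is possible. For every $\eps>0$, we construct layered directed graphs with $N$ edges and constant depth such that deciding reachability in their subgraphs requires $\Omega(N^{1-\eps})$ quantum queries. The bound is unconditional and holds even for approximate degree.

It follows that Boolean constraint satisfaction with oracle constraints on a path decomposition of width $w$ requires $2^{(1-\eps)w}$ quantum queries, matching the base of the classical algorithm. For the lattice $\{0,\dots,D\}^n$, we obtain the bound $(D+1)^{(1-\eps)n}$ for all large $D$ and $n$. For the hypercube, we rule out a quadratic speedup. Finally, we show that the quantum query exponent of detecting a directed path of length $k$ in an adjacency matrix tends to $3/2$ as $k$ grows.
\end{abstract}

\noindent\textbf{Keywords:} quantum query complexity, lower bound, dynamic programming, pathwidth, approximate degree, directed reachability

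\section{Introduction}

The purpose of dynamic programming is to share work between overlapping candidate solutions, so that the running time depends on the number of \emph{states} and not on the number of solutions. In its simplest form, it decides whether a final state can be reached from an initial state through allowed transitions. Grover search saves work in a different way: it examines unrelated candidates at the square root of the classical cost. A basic question about quantum algorithms is to what extent both savings can be had at once.

Ambainis et al.~\cite{ABI19} and Glos et al.~\cite{GKMV21} study this question as a query problem. The graph of states and potential transitions is known, and an oracle tells us which transitions are allowed. An algorithm in this model is \emph{generic}, since it applies to every dynamic program with the given graph. Their algorithms beat the classical query complexity on hypercubes and lattices, and Glos et al.\ raise the question of which graphs admit such a speedup.

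Lower bounds have been harder to obtain. The graphs arising from exponential-time algorithms are very shallow compared to their size, so a solution is a very short certificate. This excludes the usual reductions from parity and limits the adversary method with nonnegative weights. To the best of our knowledge, no lower bound with exponent above $1/2$ was known for graphs of constant or polylogarithmic depth. We show that the exponent approaches~$1$ already at constant depth.

\subparagraph*{Layered graphs.}
Let $H$ be a layered directed graph with source $s$ and sink $t$. The function $\Reach_H$ receives one bit per edge and decides whether the edges with bit $1$ contain a directed $s$-$t$-path. Our main result is as follows.

\begin{thm}\label{thm:main}
For every $\eps>0$ there is an integer $T$ such that, for all sufficiently large $N$, there is a layered graph $H$ of depth $T$ with at most $N$ edges for which $\Reach_H$ has approximate degree at least $N^{1-\eps}$. In particular, $\Reach_H$ requires $\Omega(N^{1-\eps})$ quantum queries.
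\end{thm}

The theorem transfers to dynamic programming on path decompositions, and therefore on tree decompositions. An \emph{oracle CSP} consists of Boolean variables and constraints with known scopes. A query reveals one entry of the truth table of one constraint, and the task is to decide satisfiability. Its pathwidth is that of the graph in which two variables are adjacent if they share a scope.

\begin{thm}\label{thm:pw}
For every $\eps>0$ and all sufficiently large $w$, there is an oracle CSP of pathwidth at most $w$ with $\Oh_\eps(1)$ constraints that requires $2^{(1-\eps)w}$ quantum queries.
\end{thm}

Classical dynamic programming solves these instances with $\Oh_\eps(2^w)$ queries, so the base $2$ is optimal. We stress that our bounds concern oracle access. They do not restrict algorithms that exploit the description of a particular NP-hard problem.

\subparagraph*{Lattices and the hypercube.}
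In \textsc{Lattice Path}, the vertices are $\{0,\dots,D\}^n$, a potential edge increases one coordinate by one, and we ask for a path from $0^n$ to $D^n$. Glos et al.~\cite{GKMV21} examine whether their algorithm achieves $(D+1)^{cn}$ queries for a fixed $c<1$ and large $D$, and show that it does not. Their lower bound for arbitrary algorithms is $(D+1)^{n/2}$, up to polynomial factors. We rule out such a constant $c$ for all algorithms.

\begin{thm}\label{thm:lattice}
For every $\eps>0$ and all sufficiently large $D$ and $n$, \textsc{Lattice Path} requires $(D+1)^{(1-\eps)n}$ quantum queries.
\end{thm}

The case $D=1$ is \textsc{Hypercube Path}, which models dynamic programming over subsets. Ambainis et al.~\cite{ABI19} solve it in time $1.817^n n^{\Oh(1)}$, while unstructured search gives a lower bound with base $\sqrt2$. We show that this base cannot be attained. Our constant is very small, and the optimal base remains open.

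\begin{thm}\label{thm:cube}
There is a $c>0$ such that \textsc{Hypercube Path} requires $\Omega((\sqrt2+c)^n)$ quantum queries.
\end{thm}

\subparagraph*{Additional results.}
In the adjacency matrix model, an undirected path of constant length $k$ can be detected with $\Oh(n)$ queries~\cite{BR12}. For directed paths, Cornelissen, Gilani, and Patro~\cite{CGP26} give an algorithm with $\widetilde\Oh(n^{3/2-\alpha_k})$ queries, where $\alpha_k>0$ tends to zero. The best lower bound we are aware of is $\Omega(n\sqrt{\log n})$, which follows from their reduction from graph collision and the bound in~\cite{CGK26}. We determine the limiting exponent.

\begin{thm}\label{thm:dirpath}
For every $\eps>0$ and every sufficiently large constant $k$, detecting a directed path of length $k$ in an $n$-vertex graph requires $\Omega(n^{3/2-\eps})$ quantum queries to the adjacency matrix.
\end{thm}

\subparagraph*{Technical contribution.}
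We work with the dual view of approximate degree as \emph{bounded indistinguishability}, due to Bogdanov et al.~\cite{BIVW16}: a bit is encoded by a random input so that low-degree polynomials cannot recover it. Replacing an edge by $d$ parallel connections hides its bit from degree about $\sqrt d$, but multiplies the size by $d$. Iterating this never leads beyond exponent $1/2$.

We separate these two effects. The $d$ connections are written down in encrypted form, and only the keys are encoded recursively. The keys belong to vertices shared by many connections, so a constant number of keys per encoded bit suffices. A path can still check its connection, because the keys cancel along it, as in Kilian's randomization of branching programs~\cite{Kil88}. Reusing keys leaks information along cycles. We control this leak by choosing the connections at random and interpolating over a number of hidden clusters. This kind of interpolation goes back to the collision lower bound~\cite{AS04} and was applied to random graphs by Ambainis, Childs, and Liu~\cite{ACL11}.

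\subparagraph*{Related work.}
Further quantum algorithms and time-space tradeoffs for exponential-time dynamic programming are given in~\cite{CVZZ26,Dal26,Miy26}. For the directed $n\times n$ grid, Ambainis et al.~\cite{ABI20} prove the lower bound $\Omega(n^{3/2-\eps})$, which relies on the large depth of the grid. Graph collision asks for two adjacent marked vertices in a known $n$-vertex graph, and Cornelissen et al.~\cite{CGK26} prove the lower bound $\Omega(\sqrt{n\log n})$ for it. Superlinear bounds for detecting other fixed subgraphs were obtained recently~\cite{CGZ26,GZ26}.

Near-linear bounds for functions with short certificates are known for $k$-sum~\cite{BS13} and for constant-width DNFs~\cite{She22}. The latter result builds on the recursive hardness amplification of Bun and Thaler~\cite{BT17}, whose general plan we also follow. These bounds are near-linear in the number of variables, and Bun, Kothari, and Thaler~\cite{BKT19} obtain bounds near-linear in the number of gates of a constant-depth circuit. In our setting, every \emph{occurrence} of a variable costs an edge. In particular, $\Reach_H$ has a monotone constant-depth circuit with $\Oh(N)$ wires. In the classical setting, Behnezhad, Roghani, and Rubinstein~\cite{BRR24} use a recursive construction whose inner cycles are hard to find to prove lower bounds for approximate matching.

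\subparagraph*{Organization.}
Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:outline} outlines the main construction. In Section~\ref{sec:lift}, we relate two ways of hiding bits from polynomials. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}. Section~\ref{sec:pw} treats path decompositions, lattices, and the hypercube, and Section~\ref{sec:dirpath} treats directed paths. Open questions follow in Section~\ref{sec:conclusion}.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, and $[P]\in\{0,1\}$ for the truth value of a statement $P$. Logarithms have base $2$. A \emph{layered graph} of \emph{depth} $T$ has vertex layers $V_0,\dots,V_T$, and its $i$-th \emph{edge layer} consists of edges directed from $V_{i-1}$ to $V_i$. Its \emph{size} is its number of edges. An \emph{assignment} gives a bit to each edge, and the edges with bit $1$ are \emph{open}. When considering $\Reach_H$, we assume $V_0=\{s\}$ and $V_T=\{t\}$.

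\subsection{Polynomials and Quantum Queries}

Polynomials in Boolean variables are multilinear, and $\|p\|$ is the maximum of $|p|$ over all Boolean inputs. If $p$ has $S$ variables, degree at most $g$, and $\|p\|\le1$, then by M\"obius inversion the absolute values of its coefficients sum to at most $(2S+2)^g$. The \emph{approximate degree} of $f$ is the least degree of a polynomial $p$ with $\|p-f\|\le1/3$. We denote bounded-error quantum query complexity by $Q$.

An \emph{adversary matrix} for a possibly partial Boolean function $f$ is a nonzero real symmetric matrix $\Gamma$, indexed by inputs of $f$, with $\Gamma_{xy}=0$ whenever $f(x)=f(y)$. An input may be used as an index several times. The matrix $\Gamma\circ\Delta_i$ keeps only the entries with $x_i\ne y_i$.

\begin{thm}\label{thm:known}
The following statements hold.
\begin{enumerate}
\item $Q(f)$ is at least half the approximate degree of $f$ \cite{BBC01}.
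\item Every polynomial $p$ with $\|p-\OR_K\|\le 2/5$ has degree $\Omega(\sqrt K)$ \cite{NS94}.
\item $Q(f)=\Theta(\max_\Gamma \|\Gamma\|/\max_i\|\Gamma\circ\Delta_i\|)$, where $\Gamma$ ranges over adversary matrices and the norm is the spectral norm \cite{HLS07,Rei11}; see \cite{BS13} for repeated indices.
\item The OR of $M$ copies of $f$ on disjoint variables has query complexity $\Theta(\sqrt M\,Q(f))$ \cite{HLS07,Rei11}.
\end{enumerate}
\end{thm}

We need two consequences of the inequalities of Bernstein and Markov, cf.~\cite{BE95}.

\begin{lem}\label{lem:uni}
Let $P$ be a univariate polynomial of degree at most $g\ge1$.
\begin{enumerate}
\item If $P$ has complex coefficients and $|P|\le1$ on $[0,1/2]$, then $|P(z)|\le e^{6g\sqrt{|z|}}$ for all $z\in\mathbb C$.
\item If $P$ is real, $R_0\ge4g^2$ is an integer, and $|P(R)|\le2$ for all $R\in[R_0]$, then $|P(1)-P(0)|\le 8g^2/R_0$.
\end{enumerate}
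\end{lem}

\begin{proof}
For $u=4z-1$, Bernstein's inequality gives $|P(z)|\le(|u|+\sqrt{|u^2-1|})^g$. The base is at most $1+8|z|+\sqrt{8|z|}\le(1+\sqrt{8|z|})^2\le e^{6\sqrt{|z|}}$.

For the second part, let $M$ be the maximum of $|P|$ on $[0,R_0]$. Markov's inequality gives $|P'|\le2g^2M/R_0\le M/2$ on this interval. Each of its points is within distance $1$ of $[R_0]$, so $M\le2+M/2$. Hence $M\le4$ and $|P'|\le 8g^2/R_0$.
\end{proof}

\subsection{Networks and Schemes}

\begin{dfn}
A \emph{network with $n$ wires} is a layered graph with first layer $\{s_1,\dots,s_n\}$ and last layer $\{t_1,\dots,t_n\}$. An assignment \emph{realizes} $y\in\{0,1\}^n$ if there is an open path from $s_j$ to $t_{j'}$ precisely when $j=j'$ and $y_j=1$.

A \emph{scheme} is a network together with a distribution $\mu_y$ on its assignments for each $y\in\{0,1\}^n$. Its \emph{overhead} is its size divided by $n$. Its \emph{error} is the maximum, over all $y$, of the probability that a sample from $\mu_y$ does not realize $y$.
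\end{dfn}

\begin{dfn}
For an integer $G\ge1$, a scheme is \emph{$G$-private} if $|\EE_{\mu_y}p-\EE_{\mu_{y'}}p|\le G^{-2}\|p\|$ for all $y,y'$ and all polynomials $p$ of degree less than $G$.

It is \emph{$(q,k,\gamma)$-reducing} if there is a linear map $\Lambda$ from polynomials of degree at most $q$ in the edges to polynomials of degree at most $k$ in $y$, such that $|(\Lambda p)(y)-\EE_{\mu_y}p|\le\gamma\|p\|$ for all $p$ and $y$.
\end{dfn}

\subparagraph*{Substitution.}
Consider an edge layer with at most $n$ edges and a scheme with $n$ wires. To \emph{substitute} the scheme for the layer, we give each edge its own wire, delete the edges, and insert the network. For an edge $(u,v)$ with wire $j$, we add the edges $(u,s_j)$ and $(t_j,v)$.

An assignment $x$ of the old graph induces a random assignment of the new graph. The added edges are open. The network receives a sample from $\mu_y$, where $y_j$ is the bit of the edge with wire $j$, or $0$ for an unused wire. All other edges keep their bits. If the sample realizes $y$, then reachability between the old vertices is unchanged.

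\begin{lem}\label{lem:subst}
Suppose that independent copies of a $(q,k,\gamma)$-reducing scheme are substituted for $\ell\le1/\gamma$ edge layers. For every polynomial $p$ of degree at most $q$ on the new graph, there is a polynomial $p'$ on the old graph with $|p'(x)-\EE[p\mid x]|\le2\ell\gamma\|p\|$ for all assignments $x$. It has degree at most $\ell k$ in the replaced edges and at most $q$ in the other edges.
\end{lem}

\begin{proof}
Set the added edges to $1$ and apply $\Lambda$ to one network after another, treating all other variables as parameters. By linearity, an application does not increase the degree in the other variables. It increases the norm by a factor of at most $1+\gamma$, so the total error is at most $((1+\gamma)^\ell-1)\|p\|\le2\ell\gamma\|p\|$.
\end{proof}

\section{Outline of Main Result}\label{sec:outline}

\subparagraph*{Setup.}
All quantities are measured against a growing integer $b$. We aim for a scheme of constant depth with overhead less than $b^8$ that divides the degree of polynomials by about $b^\theta$, where $\theta$ is an arbitrarily large constant. We then start with a graph computing OR and substitute this scheme for all layers a constant number of times. The approximate degree grows much faster than the size until the two almost meet.

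It suffices to construct $b^\theta$-private schemes. Splitting every bit into shares and distributing the shares over many copies of a private scheme yields a reducing scheme, at a constant-factor cost in overhead. We construct the private schemes by induction on $\theta$.

\subparagraph*{Relays and keys.}
Each of the $n$ wires is connected to about $d=b^5$ out of $n$ shared \emph{relays}. A connection of wire $j$ is \emph{selected} with probability $\lambda_j$. The random rate $\lambda_j$ is usually $0$ if $y_j=0$ and usually of order $1/d$ if $y_j=1$, but its first $k=b^2$ moments do not depend on $y_j$. A path from $s_j$ has to enter a relay through a selected connection and leave it through the same connection.

Whether a connection is selected is recorded in a label, which is encrypted by one key bit of the wire and one key bit of the relay. There are only $\Oh(n)$ edges that test keys. We protect these with the scheme for $\theta-1$, so that a polynomial of degree $b^\theta$ effectively has degree at most $k$ in them. All other edges remain unprotected, and therefore contribute to the overhead only additively.

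\subparagraph*{Forests and cycles.}
Suppose that a monomial inspects a forest of connections and at most $k$ keys. The label of a connection at wire $j$ is useless unless the branch behind it contains an inspected key. Hence the monomial sees at most $k$ connections of each wire, and its expectation is independent of $y$.

To remove the contribution of cycles, we also consider inputs in which wires and relays are split into $R$ random clusters. This multiplies the weight of each independent cycle by $R$. The expectation of a bounded polynomial is then close to a polynomial in $R$ that is bounded on a long range of integers. Its value at $R=1$, which describes our construction, is therefore close to its value at $R=0$, where only forests remain.

\section{Relation between Privacy and Degree}\label{sec:lift}

We first choose how the shares are distributed.

\begin{lem}\label{lem:part}
Let $0<\delta<1$, $r=\lceil4/\delta\rceil$, and let $K$ be sufficiently large in terms of $\delta$. Let $m,h$ be positive integers such that $m$ divides $K$ and $hm\le K^{1-\delta}$. There are $r$ partitions of $[K]$ into parts of size $m$ with the following property. If at most $h$ parts are chosen from each partition, then fewer than $2h$ elements lie in a chosen part of every partition.
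\end{lem}

\begin{proof}
Choose the partitions, with numbered parts, independently and uniformly at random. Fix $2h$ elements and $h$ part numbers for each partition. All these elements lie in chosen parts of all partitions with probability at most $(hm/K)^{2hr}$. The property thus fails with probability at most
\[
K^{2h}\Big(\frac{eK}{hm}\Big)^{hr}\Big(\frac{hm}{K}\Big)^{2hr}\le\big(e^rK^{2-\delta r}\big)^h<1.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:lift}
Let $0<\delta<1$ and $r=\lceil4/\delta\rceil$. Suppose there is a $G$-private scheme with $n$ wires, where $4$ divides $n$, of overhead at most $\omega\ge1$, depth $T$, and error $\xi$. Let $q\ge1$, $0<\gamma<1$, and
\[
h=\lceil 32q/G+\log(1/\gamma)\rceil+1.
\]
Let $K$ be a multiple of $n$ that is sufficiently large in terms of $\delta$ and satisfies $hn\le K^{1-\delta}$. Then there is a $(q,2h,\gamma)$-reducing scheme with $K$ wires, overhead at most $12r\omega$, depth $r(T+2)$, and error at most $rK\xi$.
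\end{thm}

\begin{proof}
\emph{Construction.}
Independently for each $j\in[K]$, choose uniform \emph{shares} $u_{j,1},\dots,u_{j,r}\in\{0,1\}$ subject to $u_{j,1}\oplus\dots\oplus u_{j,r}=y_j$. Create vertices $(j,i,c)$ for $0\le i\le r$ and $c\in\{0,1\}$, keeping only $s_j=(j,0,0)$ in the first layer and $t_j=(j,r,1)$ in the last. The edge from $(j,i-1,c)$ to $(j,i,c')$ is open if $c\oplus c'=u_{j,i}$. This assignment realizes $y$.

Take the partitions of Lemma~\ref{lem:part} with $m=n/4$. For each part of the $i$-th partition, we use one independent copy of the private scheme, called a \emph{block}, for the at most $n$ edges of layer $i$ that belong to this part. We substitute the disjoint union of these blocks for layer $i$. There are $4rK/n$ blocks and at most $8rK$ added edges, which gives the bounds on overhead, depth, and error.

\smallskip\noindent\emph{Decomposing a block.}
Let $\mu_w$, $w\in\{0,1\}^n$, be the distributions of the private scheme, and let $\eta=G^{-2}$. On polynomials of degree less than $G$, the functional $\mu_w-\mu_0$ has norm at most $\eta$. By the Hahn--Banach theorem, we can write
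\[
\mu_w=\mu_0+\eta\kappa_w+\rho_w
\]
with signed measures such that $\|\kappa_w\|_1\le1$ and $\rho_w$ annihilates all polynomials of degree less than $G$. Testing with the constant polynomial shows that $\kappa_w$ has total mass zero. Padding its positive and negative parts by the same measure gives $\kappa_w=\kappa_w^+-\kappa_w^-$ with probability distributions $\kappa_w^\pm$.

\smallskip\noindent\emph{Truncation.}
Let $p$ have degree at most $q$ and $\|p\|\le1$. Set the added edges to $1$ and fix the input $w_B$ of every block $B$. Let $\Psi(\sigma,\sigma')$ be the integral of $p$ with respect to
\[
\bigotimes_B\big((1-\sigma-\sigma')\mu_{w_B}+\sigma\kappa^+_{w_B}+\sigma'\kappa^-_{w_B}\big).
\]
Each factor has total mass $1$, and each monomial meets at most $q$ blocks. Thus $\Psi$ is a polynomial of degree at most $q$, and $|\Psi|\le1$ on $[0,1/2]^2$. The polynomial
\[
\Phi(\tau)=\Psi(\tau-\eta,\eta-\tau)=\sum_i\Phi_i\tau^i
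\]
is the integral of $p$ with respect to $\bigotimes_B(\mu_0+\tau\kappa_{w_B}+\rho_{w_B})$. In particular, $\Phi(\eta)$ is the expectation of $p$ given the block inputs.

For $|\tau|=2\eta$, applying Lemma~\ref{lem:uni} to each variable of $\Psi$ gives $|\Phi(\tau)|\le e^{12q\sqrt{3\eta}}\le e^{21q/G}$. Cauchy's estimate yields $|\Phi_i|\eta^i\le2^{-i}e^{21q/G}$. Hence, for $i_0=\lceil31q/G+\log(1/\gamma)\rceil$, the sum $\sum_{i\le i_0}\Phi_i\eta^i$ is within $\gamma$ of $\Phi(\eta)$. We define $(\Lambda p)(y)$ as the average of this sum over the shares. This map is linear and has the required error.

\smallskip\noindent\emph{Degree.}
By linearity, assume that $p$ is a monomial. The truncated sum expands into products with one factor per block, obtained by integrating against $\mu_0$, $\eta\kappa_{w_B}$, or $\rho_{w_B}$. At most $i_0$ factors are of the second kind. A factor of the third kind vanishes unless the monomial has at least $G$ variables in that block. So each nonzero product depends on the inputs of at most $i_0+q/G\le h$ blocks.

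Any $r-1$ shares of $y_j$ are uniformly distributed. After averaging, the product can therefore depend on $y_j$ only if all $r$ shares of $y_j$ belong to these blocks. By Lemma~\ref{lem:part}, this holds for fewer than $2h$ indices $j$. Thus $\Lambda p$ has degree at most $2h$.
\end{proof}

\section{Lower Bound for Layered Reachability}\label{sec:main}

In this section, we prove Theorem~\ref{thm:main}. We construct the distributions of the rates first, then the private schemes, and finally the hard graph.

\subsection{Construction of Rate Distributions}

The next lemma is a variant of the explicit dual polynomials for OR~\cite{BT17,Spa08}. We need both a small error and a bounded mean.

\begin{lem}\label{lem:rates}
There is an absolute constant $C_0\ge2$ such that, for all integers $b\ge2$ and $k\ge2$, there are distributions $\DD_0,\DD_1$ on $\{0,\dots,bk^2\}$ with the following properties:
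\begin{itemize}
\item their moments of order at most $k$ agree,
\item their mean is at most $C_0$,
\item $\DD_0(0)\ge1-C_0/b$ and $\DD_1(1)\ge1-C_0/b$.
\end{itemize}
\end{lem}

\begin{proof}
Let $X=\{1,2b\}\cup\{bi^2:i\in[k]\}$, a set of $k+2$ numbers. Define $\zeta(0)=1$ and
\[
\zeta(x)=-\prod_{x'\in X\setminus\{x\}}\frac{x'}{x'-x}\qquad\text{for }x\in X.
\]
Lagrange interpolation at $0$ gives $\sum_x\zeta(x)P(x)=0$ for every polynomial $P$ of degree at most $k+1$. We have $\zeta(1)<0$ and
\begin{align*}
|\zeta(2b)|&=\frac1{2b-1}\prod_{i=1}^k\frac{i^2}{|i^2-2|}=\Oh\Big(\frac1b\Big),\\
|\zeta(bi^2)|&=\frac1{bi^2-1}\cdot\frac2{|i^2-2|}\cdot\frac{2\,(k!)^2}{(k-i)!\,(k+i)!}=\Oh\Big(\frac1{bi^4}\Big),
\end{align*}
where the last fraction is at most $2$. Thus $\sum_{x>1}|\zeta(x)|=\Oh(1/b)$ and $\sum_{x>1}x|\zeta(x)|=\Oh(1)$. Since $\zeta$ sums to zero, $|\zeta(1)|=1+\Oh(1/b)$, and the positive and negative parts of $\zeta$ have the same mass $1+\Oh(1/b)$. Normalizing these parts gives $\DD_0$ and $\DD_1$, respectively.
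\end{proof}

\subsection{Construction of Private Schemes}

From now on, $b$ is a sufficiently large multiple of $4$. In the rest of Section~\ref{sec:main}, asymptotic notation refers to $b\to\infty$ with all exponents fixed.

\begin{thm}\label{thm:private}
For every integer $\theta\ge0$ there is an integer $\nu\ge1$ with the following property. For every integer $C\ge1$ and all sufficiently large $b$, there is a $b^\theta$-private scheme with $b^\nu$ wires, depth $\Oh(1)$, overhead at most $b^7\log^{\Oh(1)}b$, and error at most $b^{-C}$.
\end{thm}

For $\theta=0$, we take $\nu=1$ and $b$ disjoint edges carrying the bits $y_j$. Assume now that $\theta\ge1$ and that the theorem holds for $\theta-1$ with exponent $\nu'$. We describe the gadget for the induction step and establish its two properties.

\subparagraph*{Construction setup.}
We set
\[
\nu=\max\{5\theta+27,\,2\nu'+4\},\quad n=b^\nu,\quad k=b^2,\quad d=b^5,\quad L=\nu+6.
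\]
The words in $A=[b]^L$ are called \emph{addresses}. We identify the $n$ wires with $[b]^\nu$, and the first $\nu$ digits of an address $a$ give its \emph{owner} $\own(a)$. There are $n$ \emph{relays} with $d$ \emph{ports} each. We identify the $nd=b^{L-1}$ ports with the words in $A$ whose first digit is $1$.

\subparagraph*{Random choices.}
Given $y\in\{0,1\}^n$, we make the following choices, each with fresh randomness.
\begin{enumerate}
\item Wire $j$ draws $X_j$ from the distribution $\DD_{y_j}$ of Lemma~\ref{lem:rates}. Its \emph{rate} is $\lambda_j=X_j/(C_0d)\le1$.
\item Each wire $j$ and each relay $v$ draws a uniform \emph{key} bit, denoted $\alpha_j$ and $\beta_v$.
\item Each port $\pi$ is \emph{idle} with probability $1/2$, and otherwise draws a uniform address $a_\pi$.
\item A non-idle port $\pi$ of relay $v$ with $\own(a_\pi)=j$ draws a bit $z_\pi$ with mean $\lambda_j$. It is \emph{selected} if $z_\pi=1$, and its \emph{label} is $w_\pi=\alpha_j\oplus\beta_v\oplus z_\pi\oplus1$. Idle ports have $z_\pi=w_\pi=0$.
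\end{enumerate}

\subparagraph*{Routes.}
We connect ports to their addresses by the usual routing to random destinations, cf.~\cite{Val82}. The \emph{butterfly} has vertices $(\ell,a)$ for $0\le\ell\le L$ and $a\in A$, and its $\ell$-th edge layer joins words that agree outside position $\ell$. The \emph{route} of a non-idle port $\pi$ leads from $(0,\pi)$ to $(L,a_\pi)$ by overwriting the digits in order. A butterfly edge is open if it lies on some route and neither endpoint lies on any other route. A non-idle port is \emph{clear} if its route is vertex-disjoint from all other routes.

Consecutive open edges belong to the same route. Hence the open paths across the butterfly are exactly the routes of clear ports. A vertex in layer $\ell\ge1$ can be used by $b^{\ell-1}$ ports, each with probability $b^{-\ell}/2$. Thus
\begin{equation}\label{eq:load}
\EE[\text{number of routes through }(\ell,a)]\le
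\begin{cases}1&\text{if }\ell=0,\\ 1/b&\text{if }\ell\ge1.\end{cases}
\end{equation}

\subparagraph*{Relay gadget.}
The gadget is a network with $n$ wires. Its first half has the following edges, for all $c,c'\in\{0,1\}$:
\begin{itemize}
\item an edge from $s_j$ to $(j,c)$, which is open if $c=\alpha_j$;
\item a copy number $c$ of the butterfly with its edges reversed, open as described above;
\item an open edge from $(j,c)$ to the vertex $(L,a)$ of copy $c$, for each $a$ with $\own(a)=j$;
\item for each port $\pi$ of each relay $v$, an edge from the vertex $(0,\pi)$ of copy $c$ to $(v,c')$, which is open if $c'=c\oplus w_\pi$.
\end{itemize}
The second half is a copy of the first with all directions reversed and the same bits. In it, $s_j$ is renamed $t_j$, and $(v,c')$ is renamed $(v,c')^*$. The halves are joined by the edges from $(v,c')$ to $(v,c')^*$. Such an edge is open if $c'=\beta_v$ and $v$ has at most one selected port.

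The first, middle, and last edge layers are the \emph{key layers}. Each has $2n$ edges. The whole gadget has depth $\Oh(1)$ and size $\Oh(nb^7)$.

\begin{lem}\label{lem:connect}
The relay gadget never has an open path from $s_j$ to $t_{j'}$ with $j\ne j'$. The probability of an open path from $s_j$ to $t_j$ is at most $C_0/b$ if $y_j=0$, and at least $1/(32C_0)$ if $y_j=1$.
\end{lem}

\begin{proof}
An open path from $s_j$ reaches a relay $v$ through a clear port $\pi$ with $\own(a_\pi)=j$. It arrives at $(v,c')$ with $c'=\alpha_j\oplus w_\pi=\beta_v\oplus z_\pi\oplus1$. So it can cross the middle layer exactly if $\pi$ is the unique selected port of $v$. By symmetry, a path to $t_{j'}$ must also leave $v$ through its unique selected port, which forces $j'=j$. Thus $s_j$ reaches $t_j$ if and only if some clear port with $\own(a_\pi)=j$ is the unique selected port of its relay.

If $y_j=0$, then $\lambda_j=0$ with probability at least $1-C_0/b$, and no such port exists. If $y_j=1$, condition on $X_j=1$, which has probability at least $1/2$. Let $E_\pi$ be the event that $\pi$ is selected and $\own(a_\pi)=j$. Then $\sum_\pi\Pr[E_\pi]=1/(2C_0)$. Given $E_\pi$ and $a_\pi$,
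\begin{itemize}
\item some other event $E_{\pi'}$ occurs with probability at most $1/(2C_0)\le1/4$;
\item another port of the same relay is selected with probability at most $1/2$, since every rate has mean at most $1/d$;
\item $\pi$ is not clear with probability at most $L/b$, by \eqref{eq:load}.
\end{itemize}
So none of these happens with probability at least $1/8$. The resulting events are disjoint for different $\pi$, and we obtain the bound $\frac12\cdot\frac1{2C_0}\cdot\frac18$.
\end{proof}

\begin{lem}\label{lem:hide}
Let $p$ be a polynomial on the relay gadget with $\|p\|\le1$, of degree at most $k$ in the key layers and at most $b^\theta$ in the other edges. Then its expectations for any two inputs $y,y'$ differ by at most $b^{-2\theta-1}$.
\end{lem}

\begin{proof}
We use the parameters
\[
g_1=b^{\theta+2},\qquad g_2=bg_1,\qquad g_3=2dg_2=2b^{\theta+8},\qquad R_0=g_3^2\,b^{2\theta+2}=4b^{4\theta+18}.
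\]
The degree of $p$ is at most $g_1$, so the absolute values of its coefficients sum to $2^{\Oh(g_1\log b)}$.

\smallskip\noindent\emph{Clustered inputs.}
For $R\in[R_0]$, we change the choice of addresses as follows. Color all wires and relays independently and uniformly with $R$ colors, and condition on the coloring being \emph{balanced}, meaning that no color is used by more than $2n/R$ wires. By the Chernoff bound and $\nu\ge5\theta+27$, the excluded event has probability at most
\begin{equation}\label{eq:balanced}
Re^{-n/(3R)}\le R_0\exp(-b^{\theta+9}/12).
\end{equation}
Each port independently takes every address whose owner has the color of its relay with probability $R/(2|A|)$, and is idle otherwise. Balancedness ensures that these probabilities sum to at most $1$. All other choices are made as before. We write $\EE_{y,R}$ for the resulting expectation. For $R=1$, this is the original experiment.

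Fix a balanced coloring of the wires, but not of the relays. Then the address tuples of different relays are independent, and each single port takes each address with probability $1/(2|A|)$. In particular, \eqref{eq:load} still holds.

\smallskip\noindent\emph{Restricting to few ports.}
Consider a monomial of $p$ and let $\varphi$ be the product of its butterfly edges. Let $U$ be the set of their at most $2g_1$ endpoints, viewed in a single butterfly. Call a relay \emph{relevant} if the route of one of its ports meets $U$. The value of $\varphi$ depends only on the addresses, and it does not change if all ports of an irrelevant relay are made idle.

For a set $J$ of relays, let $\varphi^J$ be the value of $\varphi$ after all ports of relays outside $J$ are made idle. Define $\varphi_I=\sum_{J\subseteq I}(-1)^{|I\setminus J|}\varphi^J$, so that $\varphi=\sum_I\varphi_I$. The function $\varphi_I$ depends only on the addresses at $I$, is bounded by $2^{|I|}$, and vanishes unless all relays in $I$ are relevant. If $Y$ is the number of relevant relays, then
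\[
\sum_{|I|>g_2}|\varphi_I|\le2^{-g_2}\sum_i\binom Yi4^i=2^{-g_2}5^Y.
\]
Given the colors of the wires, $Y$ is a sum of independent indicators and has mean at most $2g_1$ by \eqref{eq:load}. Hence $\EE_{y,R}5^Y\le e^{8g_1}$. Let $\tilde p$ be the function obtained from $p$ by dropping the terms with $|I|>g_2$ in every monomial. For all $y$ and $R$,
\begin{equation}\label{eq:trunc}
\EE_{y,R}|p-\tilde p|\le2^{\Oh(g_1\log b)-g_2}\le2^{-g_2/2}.
\end{equation}

\smallskip\noindent\emph{Patterns.}
A remaining term involves the ports of the relays in $I$, the ports whose labels it tests, and the ports of the relays whose key edges it contains. These are at most $dg_2+g_1+dk\le g_3$ ports. Split the term according to which of them are idle and which addresses the others take. On idle ports, set $z_\pi=w_\pi=0$, and then expand $[\pi\text{ is idle}]=1-\sum_a[a_\pi=a]$. This gives $\tilde p=\sum_\psi c_\psi\psi$ with $\sum_\psi|c_\psi|\le2^{\Oh(g_3\log b)}$, where each \emph{pattern} $\psi$ has the form
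\[
\psi=f\cdot f'\cdot\prod_{\pi\in\Pi}[a_\pi=a^*_\pi].
\]
Here $|\Pi|\le g_3$, the $a^*_\pi\in A$ are fixed, and $|f|,|f'|\le1$. The function $f$ depends only on the labels of $\Pi$. The function $f'$ depends only on the keys of a set $W$ of at most $k$ wires and relays, and on the bits $z_\pi$ of those ports in $\Pi$ whose relay is in $W$. This expansion depends neither on $y$ nor on $R$.

Let $F_\psi$ be the bipartite multigraph that has, for each $\pi\in\Pi$, an edge between the relay of $\pi$ and $\own(a^*_\pi)$. Let $m_\psi$ be its cyclomatic number, i.e., edges minus vertices plus components. Given all colors, the ports in $\Pi$ take the prescribed addresses with probability $(R/(2|A|))^{|\Pi|}\le1$ if every component of $F_\psi$ is monochromatic, and with probability $0$ otherwise. Given these addresses, the expectation of $ff'$ is a number $e_y(\psi)\in[-1,1]$ that depends neither on $R$ nor on the colors.

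Without conditioning on balancedness, all components are monochromatic with probability $R^{m_\psi-|\Pi|}$. The conditioning changes this probability by at most the quantity in \eqref{eq:balanced}. Therefore the polynomial
\[
P_y(R)=\sum_\psi c_\psi\,(2|A|)^{-|\Pi|}\,e_y(\psi)\,R^{m_\psi}
\]
has degree at most $g_3$, and \eqref{eq:balanced} and \eqref{eq:trunc} give
\[
|P_y(R)-\EE_{y,R}\,p|\le2^{-g_2/2}+2^{\Oh(g_3\log b)}R_0\exp(-b^{\theta+9}/12)\le2^{-b}
\]
for all $R\in[R_0]$. In particular, $|P_y(R)|\le2$ at these points. Lemma~\ref{lem:uni} now yields
\begin{equation}\label{eq:zero}
|\EE_{y,1}\,p-P_y(0)|\le 8b^{-2\theta-2}+2^{-b}.
\end{equation}

\smallskip\noindent\emph{Forests.}
Only patterns for which $F_\psi$ is a forest contribute to $P_y(0)$. We show that $e_y(\psi)$ is independent of $y$ for such patterns. Together with \eqref{eq:zero}, this proves the lemma.

By Fourier expansion, we may assume $f=\prod_{\pi\in\Pi_1}(-1)^{w_\pi}$ for some $\Pi_1\subseteq\Pi$. If a vertex outside $W$ has odd degree in $\Pi_1$, then averaging over its key gives zero. So assume that all vertices of odd degree in $\Pi_1$ belong to $W$. Let $\Pi_2$ consist of $\Pi_1$ and the ports in $\Pi$ whose relay is in $W$. After averaging over all keys, $ff'$ becomes a function of the bits $z_\pi$, $\pi\in\Pi_2$.

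Fix a wire $j$. Different edges at $j$ lead into different components of $F_\psi-j$. For an edge in $\Pi_2$, this component contains a vertex of $W$. Indeed, if the edge is not in $\Pi_1$, then its relay is in $W$. Otherwise, we follow edges of $\Pi_1$ away from $j$ until we reach a vertex of degree one in $\Pi_1$, which is in $W$. Hence at most $k$ edges of $\Pi_2$ are incident to $j$.

Given the rates, the bits $z_\pi$ are independent. The conditional expectation of $ff'$ is thus a polynomial of degree at most $k$ in each $\lambda_j$. The rates are independent, and by Lemma~\ref{lem:rates} their moments of order at most $k$ do not depend on $y$. So neither does $e_y(\psi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:private}]
By induction, there is a $b^{\theta-1}$-private scheme with $b^{\nu'}$ wires, constant depth, overhead $\omega'\le b^7\log^{\Oh(1)}b$, and error at most $b^{-C-\nu-1}$. Apply Theorem~\ref{thm:lift} to it with $\delta=1/2$, $K=2n$, $q=b^\theta$, and $\gamma=b^{-2\theta-2}$. Then $h=\Oh(b)$, and $hb^{\nu'}\le\sqrt K$ because $\nu\ge2\nu'+4$. We substitute the resulting scheme for the three key layers of the relay gadget and call the result a \emph{unit}.

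Let $p$ be a polynomial on a unit with degree at most $b^\theta$ and $\|p\|\le1$. Lemma~\ref{lem:subst} approximates its conditional expectation within $6\gamma$ by a polynomial on the relay gadget. This polynomial has norm at most $2$, degree at most $6h\le k$ in the key layers, and degree at most $b^\theta$ in the other edges. By Lemma~\ref{lem:hide}, the expectations of $p$ for two inputs differ by at most $2b^{-2\theta-1}+12\gamma\le3b^{-2\theta-1}$.

We connect $\lceil\log^2b\rceil$ units in parallel, by identifying their first layers and their last layers. We then connect $2(C+\nu+1)$ such groups in series. All units encode the same $y$ independently. The depth is $\Oh(1)$ and the overhead is $\Oh((b^7+\omega')\log^2b)$. Changing the input from $y$ to $y'$ in one unit at a time changes the expectation of a polynomial of degree at most $b^\theta$ and norm at most $1$ by $\Oh(b^{-2\theta-1}\log^2b)\le b^{-2\theta}$ in total. Hence the scheme is $b^\theta$-private.

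It remains to bound the error. All substituted networks realize their inputs, except with probability $\Oh(b^{-C-1}\log^2b)$. If they do, reachability is the same as in the underlying relay gadgets, to which we apply Lemma~\ref{lem:connect}. There, no open path changes its wire. A wire with $y_j=0$ is connected with probability at most
\[
\big(C_0\lceil\log^2b\rceil/b\big)^{2(C+\nu+1)}\le b^{-C-\nu-1},
\]
and a wire with $y_j=1$ is disconnected with probability $e^{-\Omega(\log^2b)}$. A union bound over the $b^\nu$ wires shows that the error is at most $b^{-C}$.
\end{proof}

\subsection{Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\theta\ge2$ with $(\theta-1)/(\theta+11)>1-\eps$, and let $\nu$ be given by Theorem~\ref{thm:private}. For $0\le i\le\nu$, define
\[
\kappa=\nu(\theta+1)+1,\qquad K_i=b^{\kappa+8i},\qquad q_i=b^{1+i(\theta-1)}.
\]
Take a $b^\theta$-private scheme with $b^\nu$ wires and error at most $1/K_\nu$. For each $i<\nu$, apply Theorem~\ref{thm:lift} with $\delta=\nu/\kappa$, $K=K_i$, $q=q_{i+1}$, and $\gamma=1/b$. Here $h=\Oh(q_i/b+\log b)=o(q_i)$, so
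\[
hb^\nu\le q_\nu b^\nu=b^{\kappa-\nu}\le K_i^{1-\delta},
\]
as required. We obtain a $(q_{i+1},o(q_i),1/b)$-reducing scheme $\mathcal S_i$ with $K_i$ wires, constant depth, size at most $K_{i+1}$, and error $o(1)$.

Let $H_0$ consist of $K_0$ internally disjoint $s$-$t$-paths of length two. We obtain $H_{i+1}$ by substituting $\mathcal S_i$ for every edge layer of $H_i$. Inductively, $H_i$ has constant depth and at most $K_i$ edges per layer. Hence $H=H_\nu$ has size $\Oh(K_\nu)\le b^{\nu(\theta+11)}$.

For $y\in\{0,1\}^{K_0}$, give the first edge of the $j$-th path of $H_0$ the bit $y_j$, and open the second edge. The substitutions induce a random assignment $x$ of $H$ with $\Reach_H(x)=\OR(y)$, except with probability $o(1)$.

Suppose that a polynomial $p$ of degree at most $q_\nu$ approximates $\Reach_H$ within $1/3$. Then $\|p\|\le4/3$, and $\EE[p(x)]$ is within $1/3+o(1)$ of $\OR(y)$. We apply Lemma~\ref{lem:subst} for $i=\nu-1,\dots,0$. Since $H_i$ has constantly many layers, this gives a polynomial of degree at most $q_i$ on $H_i$, with additional error $o(1)$ in each step. In the end, a polynomial of degree at most $q_0=b$ approximates $\OR_{K_0}$ within $2/5$. As $K_0\ge b^4$, this contradicts Theorem~\ref{thm:known}.

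So the approximate degree of $\Reach_H$ exceeds $b^{\nu(\theta-1)}$. Given a large $N$, choose the largest multiple $b$ of $4$ with $b^{\nu(\theta+11)}\le N/2$. Then $b^{\nu(\theta-1)}\ge N^{1-\eps}$. Appending a path of constant length makes the depth equal to a fixed $T$. The quantum bound follows from Theorem~\ref{thm:known}.
\end{proof}

\section{Lower Bound for Path Decompositions}\label{sec:pw}

In a path decomposition, consecutive states agree in most variables. We first make the transitions of the hard graph local in this sense. The same form is then embedded into lattices and the hypercube.

\subsection{Lower Bound}

A \emph{$(B,h,T)$-trellis} has layers $\{i\}\times\{0,\dots,B-1\}^h$ for $0\le i\le T$. Each edge layer has a designated position and joins all pairs of words that agree outside this position. Its \emph{reachability problem} asks for an open path from the zero word of the first layer to the zero word of the last layer.

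We use the rearrangeability of Bene\v{s} networks~\cite{Ben65}. For a finite alphabet $\Sigma$, every permutation of $\Sigma^\ell$ is a composition of $2\ell-1$ permutations, of which the $i$-th changes only position $\min\{i,2\ell-i\}$.

\begin{lem}\label{lem:trellis}
Let $0<\eps<1$ and $h=\lceil4/\eps\rceil$. There is a $T$ such that, for all sufficiently large $B$, the reachability problem of some $(B,h,T)$-trellis requires $B^{(1-\eps)h}$ quantum queries.
\end{lem}

\begin{proof}
Take the graph $H$ from Theorem~\ref{thm:main} for $\eps/2$ and $N=B^{h-1}$, and remove its isolated vertices. We first bound the degrees. For each edge layer, give every tail an out-tree and every head an in-tree of arity at most $B$, with one leaf at depth $h-1$ for each incident edge of this layer. The original edge now joins its two leaves, and the tree edges are always open. The new graph has constant depth, in- and out-degrees at most $B$, and at most $N$ vertices per layer. Name the vertices of each layer by words of length $h-1$, using the zero word for $s$ and $t$.

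By K\H{o}nig's edge-coloring theorem, each edge layer is a union of $B$ disjoint matchings. Extend the matching with number $c\in\{0,\dots,B-1\}$ to a permutation $\sigma_c$ of all words and decompose it as above. We represent an edge $(u,\sigma_c(u))$ of this matching by a trellis path. It goes from $(u,0)$ to $(u,c)$, follows the decomposition to $(\sigma_c(u),c)$, and ends in $(\sigma_c(u),0)$. All intermediate steps are permutations, so these paths are internally disjoint.

We close all trellis edges outside these paths. On each path, one edge carries the bit of the represented edge, and the others are open. This reduces $\Reach_H$ to the reachability problem of a trellis of constant depth. Finally, $(h-1)(1-\eps/2)\ge(1-3\eps/4)h$, which gives the claimed bound for large $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pw}]
Apply Lemma~\ref{lem:trellis} with $\eps/2$ and $B=2^\beta$, where $\beta=\lfloor(w+1)/(h+1)\rfloor$. We create a group of $\beta$ Boolean variables for each of the $h$ initial digits, and one group for the new digit of each edge layer. The $i$-th constraint involves the $h$ groups describing the word before step $i$ and the new group of this step. It holds if the described edge is open. The first and last constraints also require the initial and final words to be zero.

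Satisfying assignments correspond to open paths, and each table entry is either a constant or one input bit. Every variable occurs in consecutive scopes, so the scopes form a path decomposition of width $(h+1)\beta-1\le w$. Since $h\ge8/\eps$, we have $B^{(1-\eps/2)h}\ge2^{(1-\eps)w}$ for large $w$.
\end{proof}

\subsection{Further Consequences}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Let $h,T$ be given by Lemma~\ref{lem:trellis} for $\eps/2$, and assume $D>3T$. Set
\[
B_0=\lfloor D/(T+1)\rfloor,\qquad m=\lfloor(n-1)/(h+2)\rfloor,\qquad B=B_0^m.
\]
We identify the digits of the trellis with $\{0,\dots,B_0-1\}^m$, with $0$ being the zero vector. The lattice coordinates are divided into $h$ \emph{digit registers} and two \emph{scratch registers} of $m$ coordinates each, and one \emph{clock}. Any remaining coordinates stay at $0$ for now.

We map the trellis vertex $(i,u)$ to the following point. The clock is $3i$ and all scratch coordinates are $iB_0$. Digit register $\ell$ contains $u_\ell$, shifted in every coordinate by $B_0$ times the number of the first $i$ steps with designated position $\ell$. An edge from $(i,u)$ to $(i+1,u')$ with designated position $\ell$ is represented by a monotone lattice path with three phases:
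\begin{enumerate}
\item Increase the two scratch registers by $u_\ell$ and $u'_\ell$, respectively, and then advance the clock.
\item Increase digit register $\ell$ to its new value, and then advance the clock.
\item Increase all scratch coordinates to $(i+1)B_0$, and then advance the clock.
\end{enumerate}
All coordinates remain at most $D$. On these paths, a point with clock $3i$ determines $u$, a point with clock $3i+1$ determines the trellis edge, and a point with clock $3i+2$ determines $u'$. Hence every path in their union follows a path of the trellis.

We put the bit of each trellis edge on the last lattice edge of its second phase, and open the other edges of these paths. The source is mapped to $0^n$. From the image of the sink, we open one path to $D^n$ that begins by advancing the clock. All further edges are closed. This reduces the reachability problem of the trellis to \textsc{Lattice Path}. Since $h\ge8/\eps$, we have $B_0^{mh(1-\eps/2)}\ge(D+1)^{(1-\eps)n}$ for all large $D$ and $n$.
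\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Let $D$ be a large even constant and $\beta=D^2$. The cube $\{0,1\}^\beta$ can be partitioned into symmetric chains~\cite{BTK51}, i.e., directed paths whose first and last Hamming weights sum to $\beta$. It therefore contains $M_0=\binom{\beta}{(\beta-D)/2}$ disjoint directed paths from weight $(\beta-D)/2$ to weight $(\beta+D)/2$. By Stirling's formula, $M_0\ge c_02^\beta/D$ for an absolute constant $c_0>0$.

Let $m=\lfloor n/\beta\rfloor$. Taking products of these paths in $m$ groups of $\beta$ coordinates, with the remaining coordinates set to $0$, gives $M_0^m$ disjoint copies of the lattice $\{0,\dots,D\}^m$. All copies start at the same Hamming weight and end at the same Hamming weight. We open all edges below and above this range. Within the range, we close all edges that do not belong to a copy. \textsc{Hypercube Path} then becomes the OR of $M_0^m$ disjoint instances of \textsc{Lattice Path}.

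By Theorem~\ref{thm:known} and Theorem~\ref{thm:lattice} with $\eps=1/4$, it requires
\[
\Omega\big(M_0^{m/2}D^{3m/4}\big)=\Omega\Big(\big(2^{\beta/2}\sqrt{c_0}\,D^{1/4}\big)^m\Big)
\]
queries. If $D$ is so large that $\sqrt{c_0}\,D^{1/4}\ge2$, this is $\Omega(2^{(1/2+1/\beta)n})$.
\end{proof}

\section{Lower Bound for Directed Path Detection}\label{sec:dirpath}

We gain a further factor $\sqrt N$ by leading each open edge through a vertex at a hidden position. The positions must be distinct, so the composition theorem for the adversary bound does not apply directly. We construct the adversary matrix explicitly.

\subparagraph*{Construction.}
Let $H$ be the graph of depth $T$ from Theorem~\ref{thm:main}, without isolated vertices. Replace each edge $e=(u,v)$ by two new vertices $e^-,e^+$ and the edges $(u,e^-)$ and $(e^+,v)$. Add a set $Z$ of $2N$ further vertices. For an assignment $x$ of $H$ and an injection $\sigma\colon E(H)\to Z$, the graph $G_{x,\sigma}$ also contains the edges $(e^-,\sigma(e))$ and $(\sigma(e),e^+)$ for every $e$ with $x_e=1$.

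The graph has at most $6N$ vertices. Apart from isolated vertices, it is layered with depth $4T$, first layer $\{s\}$, and last layer $\{t\}$. So it contains a directed path of length $4T$ if and only if $\Reach_H(x)=1$.

\begin{lem}\label{lem:matrix}
Computing $\Reach_H(x)$ from the adjacency matrix of $G_{x,\sigma}$ requires $\Omega(\sqrt N\cdot Q(\Reach_H))$ quantum queries.
\end{lem}

\begin{proof}
Every nonconstant entry of the adjacency matrix equals $[x_e=1\text{ and }\sigma(e)=z]$ for some edge $e$ and some $z\in Z$. Take an adversary matrix $\Gamma$ for $\Reach_H$ with $\|\Gamma\|=\Omega(Q(\Reach_H))$ and $\|\Gamma\circ\Delta_e\|\le1$ for all $e$. In the space of real functions of $\sigma$, let $P_x$ be the orthogonal projection onto the functions that depend only on the restriction of $\sigma$ to the open edges of $x$.

Let $\Gamma'$ be indexed by the pairs $(x,\sigma)$ and have blocks $\Gamma_{xy}P_xP_y$. This is an adversary matrix. All $P_x$ fix the constant function, so $\|\Gamma'\|\ge\|\Gamma\|$.

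Fix $e$ and $z$, and let $S$ be the diagonal projection onto the injections with $\sigma(e)=z$. Consider the block $(x,y)$ of $\Gamma'\circ\Delta_{e,z}$. It vanishes if $x_e=y_e=0$. It also vanishes if $x_e=y_e=1$, since then $P_x$ and $P_y$ commute with $S$. If $x_e=0$ and $y_e=1$, it equals $\Gamma_{xy}P_xP_yS=\Gamma_{xy}(P_xS)P_y$.

Let $\Gamma^{01}$ be the submatrix of $\Gamma$ with rows $x_e=0$ and columns $y_e=1$, so that $\|\Gamma^{01}\|\le1$. By symmetry,
\[
\|\Gamma'\circ\Delta_{e,z}\|=\big\|\mathrm{diag}(P_xS)\,(\Gamma^{01}\otimes I)\,\mathrm{diag}(P_y)\big\|\le\max_{x:\,x_e=0}\|P_xS\|.
\]
For $x_e=0$, the number $\|P_xS\|^2=\|P_xSP_x\|$ is the largest conditional probability of $\sigma(e)=z$ for a uniform injection, given its values on the open edges. At least $N$ positions remain available, so it is at most $1/N$. The claim follows from Theorem~\ref{thm:known}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dirpath}]
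For $k\ge4T$, take $N=\lfloor(n-k)/6\rfloor$, append a path of length $k-4T$ at $t$, and pad with isolated vertices. Theorem~\ref{thm:main} and Lemma~\ref{lem:matrix} give the bound $\Omega(N^{3/2-\eps})=\Omega(n^{3/2-\eps})$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that a constant number of directed layers can force a quantum algorithm to make almost as many queries as there are transitions. This determines the optimal base for generic dynamic programming on path and tree decompositions, as well as the limiting exponents for \textsc{Lattice Path} and for directed path detection. A quantum algorithm that improves the base for a concrete problem parameterized by pathwidth must therefore use more than oracle access to its local constraints.

Several quantitative questions remain. What is the optimal base for \textsc{Hypercube Path}? Our bound passes through lattices of very large side length, and a direct construction may give a much better constant. How many layers are needed to reach a given exponent? In particular, can reused keys give an exponent above $1/2$ for graph collision, where a certificate consists of only two bits?

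\end{document}
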